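\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Simply connected manifolds near the Miyaoka--Yau bound]{Elliptic superpotentials and simply connected manifolds near the Miyaoka--Yau bound}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Equality in the Miyaoka--Yau inequality characterises ball quotients, and these are never simply connected. Roulleau and Urz\'ua showed that simply connected surfaces nevertheless come arbitrarily close to equality. In this paper the same is proved in dimensions three, four and five: there are simply connected projective manifolds with ample canonical bundle all of whose Chern ratios are arbitrarily close to those of a ball quotient. They are built from the twisted periods of an elliptic superpotential.
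\end{abstract}

\maketitle

\section{Introduction}

The Miyaoka--Yau inequality
\begin{equation}\label{MY}
(-1)^n\,c_1^n\;\leq\;(-1)^n\,\frac{2(n+1)}{n}\,c_1^{n-2}c_2
\end{equation}
holds on every complex projective manifold of dimension $n\geq 2$ with ample canonical bundle, with equality exactly when the universal cover is the unit ball \cite{Yau}. In that case, by Hirzebruch's proportionality principle, all the Chern numbers are proportional to those of $\PP^n$.

\begin{defn}
The Chern ratios of a projective $n$-fold with $c_1^n\neq0$ are the numbers $c_I/c_1^n$, where $c_I=c_{i_1}\cdots c_{i_s}$ and $I$ runs over the partitions of $n$.
\end{defn}

\noindent A compact ball quotient has infinite fundamental group, so one may ask whether simply connected manifolds obey a stronger inequality than (\ref{MY}). For surfaces this was a long-standing problem, whose history is recounted in \cite{RU}, and the answer is negative.

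\begin{thm}[Roulleau and Urz\'ua \cite{RU}]
The slopes $c_1^2/c_2$ of simply connected minimal surfaces of general type are dense in $[2,3]$.
\end{thm}

The geography of threefolds was begun by Hunt \cite{Hunt}. The Chern ratios of manifolds with ample canonical bundle are known to be bounded \cite{CL,DS}, and recent constructions of threefolds may be found in \cite{GM,TN}. In particular Torres-Nova \cite{TN} extends to threefolds part of the theory of root covers on which \cite{RU} rests, and describes the difficulties caused by their singularities. To our knowledge it has not been decided, for any $n\geq3$, whether simply connected manifolds approach equality in (\ref{MY}).

The aim of this paper is to settle this for $n=3,4,5$. In each of these dimensions we construct \emph{simply connected projective manifolds with ample canonical bundle whose Chern ratios all tend to those of $\PP^n$} (Theorem \ref{main}). The question remains open for $n\geq6$.

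The construction has a parallel in the theory of Frobenius manifolds. Riley and Strachan \cite{RS} computed Dubrovin's dual structure \cite{Dub} on a Jacobi group orbit space by writing the superpotential $\lambda$ as a product of theta functions and working with its zeros and poles instead of its critical points. The natural coordinates are then the zeros of $\lambda$ and the modulus $\tau$, and discriminant strata are reached by giving the zeros multiplicities. A similar description applies to the monodromy of the twisted periods $\int\lambda^{-1/6}dv$. The residues of $d\log\lambda$ determine the local monodromies, which are complex reflections, and the coordinate $\tau$ fibres the resulting ball quotient over a Euclidean orbifold. Reflections are used to destroy the fundamental group by altering finitely many fibres. Isogenies of the base then make the cost of these alterations negligible.

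Several ingredients come from elsewhere. The lattices that arise are those of Deligne and Mostow \cite{DM,Mos}, and forgetful maps between such ball quotients were studied by Deraux \cite{Der}. Isogenies were used to make error terms negligible by Hirzebruch \cite{Hir} and in \cite{RU}, and base change was used to control Chern slopes by Sommese \cite{Som}. Reading off the fundamental group from special fibres goes back to Nori \cite{Nori} and Xiao \cite{Xiao}. Ampleness relies on a theorem of Brunebarbe \cite{Bru}.

\section{A superpotential construction}

Let $\vartheta_1(v)=\vartheta_1(v|\tau)$ be the odd theta function and $\wp$ the Weierstrass function of the lattice $\pi\Z+\pi\tau\Z$. Consider the superpotential
\begin{equation}\label{super}
\lambda(v)=e^{2\pi iu}\,\frac{\prod_{j=1}^{n-1}\left[\vartheta_1(v-z_j)\,\vartheta_1(v+z_j)\right]^{k_j}}{\vartheta_1(2v)^2}\,,
\end{equation}
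where
\[
(k_j)=(2,2)\,,\quad(2,1,1)\,,\quad(1,1,1,1)\qquad\text{for}\qquad n=3\,,\ 4\,,\ 5\,.
\]
Since $\sum k_j=4$ this is an even elliptic function. For $n=5$ its zeros collide on the mirrors $z_i=\pm z_j$ of type $D_4$, and the other two cases are strata of this discriminant. Put $x=\wp(v)$ and $x_j=\wp(z_j)$, and let $e_1,e_2,e_3$ and $e_4=\infty$ be the branch values of $\wp$.

\begin{lem}
Up to a factor independent of $v$,
\[
\lambda^{-1/6}\,dv=\prod_{i=1}^3(x-e_i)^{-1/3}\prod_{j=1}^{n-1}(x-x_j)^{-k_j/6}\,dx\,.
\]
\end{lem}

\begin{proof}
The differential $d\log\lambda$ has residue $k_j$ at $\pm z_j$, residue $-2$ at the four half-periods, and no other poles. So $\lambda$ is a constant multiple of $\prod(x-x_j)^{k_j}/\wp'^2$. Now use $\wp'^2=4\prod(x-e_i)$ and $dv=dx/\wp'$.
\end{proof}

The twisted periods are therefore hypergeometric integrals attached to $n+3$ weighted points of $\PP^1$. The $e_i$, including $e_4$, have weight $\frac13$, the $x_j$ have weight $k_j/6$, and the total weight is $2$. Points of weight $\frac13$ will be called \emph{heavy}, and points of weight $\frac16$ \emph{light}.

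Let $Y$ be the space of configurations in which coincident points have total weight less than $1$, taken modulo $PGL_2(\C)$ and permutations of the light points. Let $Y^\circ\subset Y$ be the locus of distinct points. Write $\cO=\Z[e^{2\pi i/3}]$. The weights satisfy Mostow's half-integrality condition, and so the following holds.

\begin{thm}[Deligne and Mostow \cite{DM,Mos}]\label{DMthm}
There is a Hermitian $\cO$-lattice $L$ of signature $(n,1)$, with associated ball $\B$, such that the projective monodromy of $\pi_1(Y^\circ)$ is a subgroup $\Gamma$ of finite index in $PU(L)$, and the period map induces an isomorphism of varieties $Y\cong\B/\Gamma$. The map $\B\to Y$ is unramified over $Y^\circ$. Over a general point of a divisor on which two points collide, it is locally the quotient by a complex reflection, namely the monodromy around that divisor. This reflection has order $3$ if both points are heavy or both are light, and order $2$ otherwise.
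\end{thm}

Call a reflection of order $3$ in $\Gamma$ \emph{vertical} if its mirror lies over a divisor $e_i=e_{i'}$, and \emph{horizontal} if its mirror lies over one of the other collision divisors.

No three of the $e_i$ coincide on $Y$. Their cross-ratio, which is the modular function of level two of $\tau$, is therefore a morphism $\phi:Y\to\PP^1$. Over $\PP^1\setminus\{0,1,\infty\}$ the space $Y^\circ$ is a fibre bundle. Its fibre $Y^\circ_t$ is a connected configuration space of $n-1$ points on a sphere with four punctures. Let
\[
\Delta=\{w\mapsto\zeta w+a\;:\;\zeta^3=1,\ a\in\cO\}
\]
be the Euclidean triangle group of type $(3,3,3)$, and identify $\C/\Delta$ with $\PP^1$ so that the cone points are $0,1,\infty$.

\begin{lem}\label{lift}
The map $\phi$ lifts to a holomorphic function $w:\B\to\C$, equivariant for a surjection $\chi:\Gamma\to\Delta$ whose kernel is the image of $\pi_1(Y_t^\circ)$. Horizontal reflections lie in $\ker\chi$. Every rotation $\delta\in\Delta$ equals $\chi(\rho)$ for some vertical reflection $\rho$, and if $w_0$ is the centre of $\delta$ then $w-w_0$ vanishes to first order along the mirror of $\rho$.
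\end{lem}

\begin{proof}
The fibres of $\phi$ over $0,1,\infty$ consist of the divisors $e_i=e_{i'}$, each with multiplicity one. By Theorem \ref{DMthm} their preimages in $\B$ have multiplicity three. Hence $\B\to\PP^1$ lifts locally to $\C$, uniquely up to $\Delta$, and it lifts globally since $\B$ is simply connected. The homomorphism $\chi$ is induced by the surjections
\[
\pi_1(Y^\circ)\to\pi_1(\PP^1\setminus\{0,1,\infty\})\to\Delta\,.
\]
The quotient of $\Gamma$ by the image of $\pi_1(Y_t^\circ)$ is a quotient of the middle group in which the three standard loops have trivial cubes. It surjects onto $\Delta$, so it equals $\Delta$.

A horizontal mirror dominates $\PP^1$, so its reflection fixes an open set of values of $w$ and lies in $\ker\chi$. Along a vertical mirror $w-w_0$ is a cube root of a local parameter on $\PP^1$. It therefore vanishes simply, and the reflection maps to a rotation about $w_0$. All rotations are obtained from these by conjugation and inversion.
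\end{proof}

\begin{lem}\label{finite}
The group $\pi_1(Y^\circ_t)$ becomes finite after killing the meridians of the collisions of order $3$ and the squares of the meridians of the collisions of order $2$.
\end{lem}

\begin{proof}
For $n=3$ all collisions have order $3$, and $Y_t^\circ$ is their complement in $\PP^1\times\PP^1$, so the quotient is trivial. Otherwise there are $b=2$ or $b=4$ light points. Killing the meridians of their mutual collisions amounts to allowing these collisions. With the heavy points fixed, the light points then range over the complement of hyperplanes in general position in ${\rm Sym}^b\,\PP^1=\PP^b$. This complement has abelian fundamental group generated by meridians, and these now have order at most two. This settles $n=5$. For $n=4$ the space is a bundle of such complements over the four-punctured $x_1$-sphere, and the meridians of the divisors $x_1=e_i$ kill the fundamental group of the base.
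\end{proof}

\section{The orbit space $\B/\Gamma(m)$}

Take the Hermitian form to be $\cO$-valued, let $L^*\supset L$ be the dual lattice, and put $\varpi=\sqrt{-3}$. Define
\[
U(m)=\{\gamma\in U(L)\;:\;(\gamma-1)L^*\subset m\varpi L\}\,.
\]
For $3\,|\,m$ this normal subgroup is neat, since its eigenvalues are congruent to $1$ modulo $3$. In particular it embeds in $PU(L)$. Let $\Gamma^+\subset\Gamma$ consist of the elements which $\chi$ maps to translations, and put
\[
\Gamma(m)=\Gamma^+\cap U(m)\,,\qquad Q=\Gamma/\Gamma(m)\,,\qquad X=\B/\Gamma(m)\,.
\]
The image in $Q$ of $r\in\Gamma$ will be written $\bar r$.

Let $M=X\cup D$ be the toroidal compactification, on which $Q$ acts. We use the following standard facts \cite{AMRT,BT,Mum}.
\begin{itemize}
\item $M$ is a projective manifold, and $D$ is a disjoint union of abelian varieties with ample conormal bundles.
\item The fundamental group of a component of $D$ is the cusp group modulo its infinite cyclic centre. The Chern class of its normal bundle is, up to sign, the commutator pairing.
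\item $K_M+D$ is the pull-back of an ample class on the Baily--Borel compactification, which contracts $D$. Hence $K_M+D-\eta D$ is ample for small $\eta>0$.
\item The Chern numbers of $T_M(-\log D)$ are proportional to those of $\PP^n$.
\end{itemize}
The next lemma, which is the reason for the particular form of $U(m)$, is proved in the appendix.

\begin{lem}\label{level}
There is a multiple $m_0$ of $3$ such that the following hold whenever $m_0\,|\,m$.
\begin{itemize}
\item[(a)] The map from $M$ to the compactification at level $m_0$ has ramification index $m/m_0$ along every component of $D$.
\item[(b)] If $r\in\Gamma$ is a reflection of order $3$ with multiplier $\zeta$, then the fixed locus of $\bar r$ on $M$ is a smooth divisor $R_r$, transverse to $D$, and $\bar r$ acts on its normal bundle by $\zeta$.
\item[(c)] The divisors $K_M-R_r$ and $K_M-2R_r$ are ample on every component of $D$.
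\end{itemize}
\end{lem}

We also need a bound on gonality.

\begin{thm}[Brunebarbe {\cite[Corollary 1.2]{Bru}}]\label{gon}
Let $\mathcal L$ be a torsion-free $\Z$-local system on a complex variety, whose complexification underlies a polarised variation of Hodge structure with a period map having discrete fibres. Given $d$, for all but finitely many primes $\ell$, every curve in the finite \'etale cover defined by the trivialisations of $\mathcal L/\ell\mathcal L$ has gonality at least $d$.
\end{thm}

\begin{prop}\label{M}
Let $m=m_0\ell$ with $\ell$ a large prime. Then $K_M$ is ample and every irreducible curve in $M$ of gonality at most $3$ lies in $D$. As $\ell\to\infty$ the Chern ratios of $M$ tend to those of $\PP^n$.
\end{prop}

\begin{proof}
Let $(M_0,D_0)$ be the compactification at level $m_0$, with canonical class $K_0$. Under the finite map $M\to M_0$ the divisors $K_0+D_0$ and $D_0$ pull back to $K_M+D$ and $\ell D$. So $K_M$ is the pull-back of $K_0+D_0-\ell^{-1}D_0$, which is ample for large $\ell$.

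The lattice $L$ defines a variation of Hodge structure on $\B/\Gamma(m_0)$ whose period map is an immersion, and $L/\ell L$ becomes trivial on $X$. Gonality does not increase on passing to the image of a curve under a finite map, so the second statement follows from Theorem \ref{gon}.

The restriction of $\Omega_M^1(\log D)$ to $D$ is an extension of trivial bundles. The residue sequence therefore gives
\[
c(\Omega^1_M)=c(\Omega^1_M(\log D))(1-D)=c(\Omega^1_M(\log D))-D\,.
\]
So the Chern numbers of $M$ equal the logarithmic ones, except that $K_M^n=(K_M+D)^n+(-D)^n$. Finally $D^n/(K_M+D)^n=\ell^{-n}D_0^n/(K_0+D_0)^n\to0$.
\end{proof}

Fix such an $m$. The group $\Lambda=\chi(\Gamma(m))$ is a lattice of translations. The group $Q$ acts on the elliptic curve $E=\C/\Lambda$ with quotient $\PP^1$, and the translation parts of its elements are torsion points. The function $w$ induces a $Q$-equivariant map $X\to E$. This is algebraic, being a lift of $\phi$ through a finite map. A rational map from a manifold to an elliptic curve is regular, so we obtain
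\[
f:M\longrightarrow E\,.
\]
Let $Q'$ be the image of $\ker\chi$ in $Q$. It preserves every fibre of $f$.

\begin{lem}\label{fibres}
The fibres of $f$ are connected, and each has a component of multiplicity one. A general fibre contains a dense open set which is a Galois covering of some $Y_t^\circ$ with group $Q'$.
\end{lem}

\begin{proof}
By Lemma \ref{lift} the components of the preimage of $Y^\circ_t$ in $X$ are indexed by $\Gamma/(\Gamma(m)\ker\chi)=\Delta/\Lambda$. So are the points of $E$ over $t$. Each of these points thus carries exactly one component, and its covering group is $Q'$. For general $t$ this component is dense in its fibre, so all fibres are connected.

A fibre over $t\neq0,1,\infty$ meets the preimage of $Y^\circ$, on which $f$ is a submersion. The other fibres contain a vertical mirror, which has multiplicity one by Lemma \ref{lift}.
\end{proof}

Let $E^\circ\subset E$ be a non-empty $Q$-invariant Zariski open set, lying over $\PP^1\setminus\{0,1,\infty\}$, over which $f$ is smooth. If $r$ is horizontal then $R_r$ meets every fibre over $E^\circ$. The intersection is transverse, because $f$ is $\bar r$-invariant.

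\section{The twisted orbit space $\tilde V/H$}

We first construct a curve $C$, with an action of a subgroup $H$ of $Q$, whose stabilisers are generated by reflections and whose quotient is rational.

Choose horizontal reflections $r_1,\ldots,r_l$, with $l\geq3$ and repetitions allowed, such that the elements $\bar r_i^{\pm1}$ include the images of all horizontal reflections. Call a point of $\PP^1=E/Q$ \emph{good} if it is the image of a torsion point of $E^\circ$. Good points are dense. Put $d=|Q|$ and let $\beta:\PP^1\to\PP^1$ be a cyclic cover of degree $d$ branched at two good points $t_0,t_1$. Choose $3l$ distinct non-critical points $y_j$ with good images. Give the source of $\beta$ cone points of order $3$ at the $y_j$ and at the $3d$ points over $0,1,\infty$. The resulting orbifold is $\mathbb H/G$ for a Fuchsian group $G$. As in Lemma \ref{lift}, $\beta$ lifts to a map $\mathbb H\to\C$, equivariant for a homomorphism $\beta_*:G\to\Delta$.

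Join $t_0$ to $t_1$ by an arc missing $0,1,\infty$. Take standard loops around $0,1,\infty$, based at $t_0$ and not crossing this arc, and let $\delta_1,\delta_2,\delta_3$ be the rotations they define. Their lifts to the $d$ successive sheets of $\beta$, together with loops around the $y_j$, give a presentation
\[
G=\langle a_1,\ldots,a_{3d},b_1,\ldots,b_{3l}\;|\;a_i^3=b_j^3=a_1\cdots a_{3d}\,b_1\cdots b_{3l}=1\rangle
\]
with $\beta_*(a_{3i+j})=\delta_j$ for $j=1,2,3$, and $\beta_*(b_j)=1$. The $b_j$ all rotate $\mathbb H$ by the same cube root of unity $\zeta_0$. Inverting the $r_i$ where necessary, we may assume that they all have multiplier $\zeta_0$. Choose vertical reflections $\rho_j$ with $\chi(\rho_j)=\delta_j$, and define $\psi:G\to Q$ by
\[
\psi(a_{3i+j})=\bar\rho_j\,,\qquad\psi(b_{3i-2})=\psi(b_{3i-1})=\psi(b_{3i})=\bar r_i\,.
\]
The long relation is respected because $(\bar\rho_1\bar\rho_2\bar\rho_3)^d=1$. Each generator has an image of order $3$, since $\Gamma(m)$ is torsion-free.

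Put $H=\psi(G)$ and $C=\mathbb H/\ker\psi$, so that $C/H=\PP^1$. The homomorphisms $\psi$ and $\beta_*$ induce the same action of $G$ on $E$. The lift of $\beta$ therefore descends to an $H$-equivariant map $g:C\to E$. The points of $C$ with non-trivial stabiliser form two sets, $S$ over $\beta^{-1}\{0,1,\infty\}$ and $T$ over the $y_j$. Their stabilisers are generated by conjugates of the $\bar\rho_j$ and of the $\bar r_i$ respectively. One has $|S|=d|H|$, $|T|=l|H|$ and $\deg K_C=|H|(2d+2l-2)$. Hence
\begin{equation}\label{deg}
\deg(K_C-2S-T)=|H|(l-2)>0\,.
\end{equation}
The map $g$ is unramified at $S$, and $g(S)$ consists of torsion points. It is ramified at $T$, and all its critical values are torsion points of $E^\circ$.

Choose $N_0$ annihilating $g(S)$, the critical values of $g$, and the translation parts of the action of $Q$ on $E$. For a positive integer $N\equiv1\pmod{N_0}$ the map $Ng:C\to E$ is again equivariant. It has the same critical points as $g$, and it agrees with $g$ at these points and on $S$. Define
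\[
V=\{(x,c)\in M\times C\;:\;f(x)=Ng(c)\}\,,
\]
with projections $p:V\to M$ and $h:V\to C$. At each point of $V$ one of $f$ and $Ng$ is a submersion, so $V$ is smooth, with trivial normal bundle in $M\times C$. It is connected by Lemma \ref{fibres}.

The group $H$ acts diagonally on $V$, and it acts freely away from the fibres over $S\cup T$. Lemma \ref{level}(b) describes the remaining fixed points.
\begin{itemize}
\item Let $c\in S$ have stabiliser $\langle\bar\rho\rangle$. Then $p$ identifies a neighbourhood of $h^{-1}(c)$ with a neighbourhood of $f^{-1}(g(c))$. The fixed locus there consists of the components of $R_\rho$ lying in this fibre. Let $R\subset V$ be the union of these smooth divisors, over all $c\in S$.
\item Let $c\in T$ have stabiliser $\langle\bar r\rangle$, where $r$ is conjugate to some $r_i$. The fixed locus in the smooth fibre $h^{-1}(c)$ is its intersection with $R_r$. This has codimension two in $V$, and $\bar r$ acts on its normal bundle by the scalar $\zeta_0$. Let $Z\subset V$ be the union of these loci, over all $c\in T$.
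\end{itemize}
Let $\tilde V$ be the blow-up of $V$ along $Z$, with exceptional divisor $\cE$. The letters $p$ and $h$ will also denote the induced maps on $\tilde V$. The points of $\tilde V$ with non-trivial stabiliser form the smooth divisor $R+\cE$, along which the stabilisers act as reflections of order $3$. Hence
\[
W_N=\tilde V/H
\]
is a projective manifold, and $q:\tilde V\to W_N$ is ramified to order $3$ along $R+\cE$ and nowhere else.

\begin{lem}\label{chern}
For every partition $I$ of $n$,
\[
c_I(W_N)=\frac{N^2\deg g}{|H|}\,c_I(M)+{\rm const}\,,
\]
where the constant does not depend on $N$.
\end{lem}

\begin{proof}
Since the normal bundle of $V$ is trivial, $c(T_V)=p^*c(T_M)\,(1-h^*K_C)$. Also $(h^*K_C)^2=0$ and $\deg p=N^2\deg g$. So $c_I(V)-N^2\deg g\cdot c_I(M)$ is $\deg K_C$ times an intersection number on a fibre of $f$, and is independent of $N$.

Blowing up changes $c_I$ by an amount determined by $Z$ and the Chern classes of its normal bundle \cite[Theorem 15.4]{Ful}. Next,
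\[
q^*c(T_{W_N})=c(T_{\tilde V})\,\frac{1+3(R+\cE)}{1+(R+\cE)}\,.
\]
Thus $|H|\,c_I(W_N)-c_I(\tilde V)$ is determined by $R+\cE$ and its normal bundle. Since $Ng=g$ on $S\cup T$, none of these data depends on $N$.
\end{proof}

\begin{prop}\label{ample}
The canonical bundle of $W_N$ is ample.
\end{prop}

\begin{proof}
Write $W=W_N$. We have $K_V=p^*K_M+h^*K_C$, and so
\begin{eqnarray}
q^*K_W&=&p^*K_M+h^*K_C-\cE-2R\label{K1}\\
&=&p^*K_M+h^*(K_C-2S-T)+(h^*T-\cE)+2(h^*S-R)\,.\label{K2}
\end{eqnarray}
In (\ref{K2}) the first term is nef and big, and the second is nef by (\ref{deg}). The last two are effective and supported in fibres of $h$. So $K_W$ is big, and $q^*K_W$ has positive degree on every curve which dominates $C$.

We claim that $K_W$ has positive degree on every rational curve $\sigma_0\subset W$. Let $\sigma\subset\tilde V$ be an irreducible curve over $\sigma_0$. By the above we may assume that $\sigma$ lies over a point $c\in C$. The stabiliser of $c$ has order $1$ or $3$, and so $\sigma\to\sigma_0$ has degree $1$ or $3$.

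If $p(\sigma)$ is a point then $\sigma$ is a fibre of $\cE\to Z$, and (\ref{K1}) gives $q^*K_W\cdot\sigma=1$. Otherwise $p(\sigma)$ is a curve of gonality at most $3$, and by Proposition \ref{M} it lies in $D$. Abelian varieties contain no rational curves, so $\sigma\to\sigma_0$ has degree $3$. Hence $c\in S\cup T$, with stabiliser $\langle\bar r\rangle$ say, and $\sigma$ is not contained in the pointwise fixed divisor $R+\cE$. For $c\in T$ it follows that $\sigma$ lies in the strict transform of the fibre. This is isomorphic to the fibre itself, and $\cE$ restricts on it to $R_r$. Thus (\ref{K1}) gives
\[
q^*K_W\cdot\sigma=\begin{cases}(K_M-2R_r)\cdot p(\sigma)\,,&c\in S\,,\\(K_M-R_r)\cdot p(\sigma)\,,&c\in T\,.\end{cases}
\]
Both numbers are positive by Lemma \ref{level}(c), which proves the claim.

By the cone theorem $K_W$ is nef, and by the base point free theorem it defines a birational morphism to the canonical model \cite{KM}. The exceptional locus of this morphism is covered by contracted rational curves \cite[Theorem 2]{Kaw}. These would have $K_W$-degree zero, so the morphism is an isomorphism.
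\end{proof}

\begin{prop}\label{pi}
The fundamental group of $W_N$ is finite.
\end{prop}

\begin{proof}
Again write $W=W_N$. The map $W\to C/H=\PP^1$ has connected fibres, and we first check that each has a component of multiplicity one. Over a free orbit the fibre is a fibre of $f$, and Lemma \ref{fibres} applies.

Over the orbit of $c\in S\cup T$ it suffices to find a component of $R+\cE$ with multiplicity one in $h^*c$. Indeed $q$ is ramified to order $3$ along such a component, and so is $C\to\PP^1$ at $c$. For $c\in T$ any component of $\cE$ over $c$ will do, and there is one because $R_r$ meets the fibre. For $c\in S$ we may assume that $c$ comes from the fixed point of some $a_{3i+j}$. Then $g(c)$ is the class of the centre of $\delta_j$, and the mirror of $\rho_j$ gives the required component by Lemma \ref{lift}.

By Nori's lemma \cite[Lemma 1.5]{Nori}, when a fibration of manifolds has connected fibres, each with a reduced component, the fundamental group of a general fibre surjects onto the kernel of the map to the fundamental group of the base. So for a general fibre $F=h^{-1}(c_0)$ the map
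\[
\pi_1(F)\to\pi_1(V)=\pi_1(\tilde V)\to\pi_1(W)
\]
is surjective. We must show that its kernel $J$ has finite index.

Regard $F$ as a fibre of $f$. Let $\Pi$ be the group of all lifts of elements of $Q'$ to the universal cover of $F$, so that $\Pi/\pi_1(F)=Q'$. Let $\Pi_0$ be the normal subgroup generated by those lifts of images of horizontal reflections which have a fixed point. By Lemma \ref{fibres}, $\pi_1(Y_t^\circ)$ surjects onto $\Pi$. The meridian of a collision divisor maps to a lift, with a fixed point, of the corresponding reflection, and this lift has the same order as the reflection. By Lemma \ref{finite}, $\Pi_0$ has finite index in $\Pi$.

We next show that
\begin{equation}\label{comm}
[\Pi_0,\pi_1(F)]\subset J\,.
\end{equation}
Fix $i$, and choose $c\in T$ with stabiliser $\langle\bar r_i\rangle$. Join $c_0$ to $c$ by a path in $(Ng)^{-1}(E^\circ)$. Over $E^\circ$ the map $f$ is a proper $Q'$-invariant submersion. Parallel transport therefore gives a $Q'$-equivariant diffeomorphism from $F$ to $F_c=h^{-1}(c)\subset V$, which carries $J$ to the kernel of $\pi_1(F_c)\to\pi_1(W)$. Now $F_c$ embeds in $\tilde V$ as its strict transform, and the resulting map $F_c\to W$ is invariant under $\bar r_i$. So for any fixed point $x$ of $\bar r_i$, a loop at $x$ and its image under $\bar r_i$ have the same image in $W$. This says that every lift of $\bar r_i$ with a fixed point acts trivially, by conjugation, on $\pi_1(F)/J$. Such lifts generate $\Pi_0$, and (\ref{comm}) follows.

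Finally put $P=\Pi_0\cap\pi_1(F)$, which has finite index in both groups. The finitely generated abelian group $P/[\Pi_0,P]$ is the group of coinvariants of $H_1(P,\Z)$ under the finite group $\Pi_0/P$. Its rank is thus the dimension of $H_1(\Pi_0,\Q)$. This is zero, because $\Pi_0$ is generated by elements of finite order. So $[\Pi_0,P]$ has finite index in $\pi_1(F)$, and by (\ref{comm}) so does $J$.
\end{proof}

\begin{thm}\label{main}
Let $n=3$, $4$ or $5$, and let $\varepsilon>0$. There is a simply connected complex projective manifold $W$ of dimension $n$, with ample canonical bundle, such that
\[
\left|\frac{c_I(W)}{c_1^n(W)}-\frac{c_I(\PP^n)}{c_1^n(\PP^n)}\right|<\varepsilon
\]
for every partition $I$ of $n$. In particular the constant $2(n+1)/n$ in the Miyaoka--Yau inequality cannot be improved for simply connected manifolds of these dimensions.
\end{thm}

\begin{proof}
By Proposition \ref{M} choose $m$ so that the Chern ratios of $M$ are within $\varepsilon/2$ of those of $\PP^n$. By Lemma \ref{chern} choose $N$ so that the Chern ratios of $W_N$ are within $\varepsilon/2$ of those of $M$. Let $W$ be the universal cover of $W_N$. It is a finite cover by Proposition \ref{pi}, so it is projective and has the same Chern ratios. Its canonical bundle is ample by Proposition \ref{ample}. The last statement holds because $c_1^n/c_1^{n-2}c_2=2(n+1)/n$ on $\PP^n$.
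\end{proof}

\section*{Comments}

For threefolds, Theorem \ref{main} says that $(8/3,1/6)$ is a limit of the pairs $(c_1^3/c_1c_2,\,c_3/c_1c_2)$ of simply connected manifolds with ample canonical bundle. Thus the inequality $K^3\leq64\chi(K)$ is asymptotically sharp among them. Several questions remain.

\begin{itemize}
\item The construction stops at $n=5$. For the cross-ratio of four of the points to be regular on $Y$, any three of them must have total weight at least $1$. The four then have total weight at least $\frac43$, which leaves room for at most four light points. Higher dimensions would need other lattices, fibred over a curve, with fibre group generated up to finite index by reflections.

\item For surfaces one can prescribe the fundamental group and still approach the bound; see \cite{FL} and the references there. We do not know whether this is possible for $n\geq3$.

\item The examples have very large Chern numbers, and no attempt has been made to estimate the rate of convergence in terms of $c_1^n$.
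\end{itemize}

\appendix
\section{Congruence subgroups and the fixed loci of reflections}

Here we prove Lemma \ref{level}. For a primitive isotropic vector $\xi\in L$ and real $t$, put
\[
\nu_\xi(t)=1+t\varpi\langle\,\cdot\,,\xi\rangle\,\xi\,.
\]
These transformations form the centre of the unipotent radical at the cusp $\xi$. Since $\langle L^*,\xi\rangle=\cO$ and $\cO\cap i\mathbb R=\varpi\Z$, we have
\begin{equation}\label{content}
(\nu_\xi(t)-1)L^*\subset kL\ \Longleftrightarrow\ t\in k\Z\ \Longleftrightarrow\ \nu_\xi(t)\in U(k)
\end{equation}
for every positive integer $k$.

\medskip
\noindent\emph{The choice of $m_0$.} Call an element of $U(L)$ of order $3$ which fixes a hyperplane a \emph{triflection}. Call it positive or negative according to the sign of the norm of its root. A reflection of order $3$ in $\Gamma$ is represented by a positive triflection. Indeed, the eigenvalue of multiplicity $n$ of any representative lies in $\Q(\varpi)$, and so is a unit of $\cO$.

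There are finitely many conjugacy classes of triflections \cite{Bor}. Suppose that two triflections, with roots $a$ and $a'$, are conjugate modulo every integer. By compactness they are conjugate in $U(L\otimes\Z_\ell)$ for every prime $\ell$. Then $\langle a,a\rangle/\langle a',a'\rangle$ is a local norm from $\Q(\varpi)$ at every finite place, and it is positive by Hilbert reciprocity. We may therefore choose $m_0>n$ such that:
\begin{itemize}
\item[(i)] no positive triflection is congruent to a negative one modulo $m_0$;
\item[(ii)] $m_0$ is divisible by $3$, and by the index in $PU(L)$ of the largest normal subgroup contained in $\Gamma^+$.
\end{itemize}

\medskip
\noindent\emph{Proof of} (a). Since $\nu_\xi(1)\in U(L)$, condition (ii) gives $\nu_\xi(m_0)\in\Gamma^+$ for all $\xi$. By (\ref{content}) the centre of the cusp group of $\Gamma(m)$ at $\xi$ is $\nu_\xi(m\Z)$. The ramification index is the index of this group in $\nu_\xi(m_0\Z)$.

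\medskip
\noindent\emph{Proof of} (b). Represent $r$ by a triflection, so that $(r-1)(r-\zeta)=0$. Any $\gamma\in r\Gamma(m)$ has the form $r+\epsilon$ with $\epsilon L^*\subset m\varpi L$. Since $(\gamma-1)(\gamma-\zeta)=(r-1)\epsilon+\epsilon(r-\zeta)+\epsilon^2$, we obtain
\begin{equation}\label{poly}
(\gamma-1)(\gamma-\zeta)L^*\subset m\varpi L\,.
\end{equation}

Suppose that $\gamma$ fixes a point of $\B$ or a cusp. Each eigenvalue $\alpha$ of $\gamma$ is then a root of unity. By (\ref{poly}) the number $(\alpha-1)(\alpha-\zeta)/m\varpi$ is an algebraic integer. All its conjugates have modulus less than one, so it vanishes. If $\zeta$ has multiplicity $j$, comparing the traces of $\gamma$ and $r$ gives $j\equiv1\pmod m$. As $m>n$, the eigenvalues of $\gamma$ are $\zeta,1,\ldots,1$.

If $\bar r$ fixes a point of $X$, then some such $\gamma$ fixes a point of $\B$ above it. This $\gamma$ has finite order, so it is a triflection, and it is positive by (i). Thus $\bar r$ acts near the point as a reflection with multiplier $\zeta$.

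Now let $\bar r$ fix a point of the boundary component $A$ belonging to $\xi$. We may choose $\gamma\in r\Gamma(m)$ which fixes the cusp and also a point of the affine space $\C^{n-1}$ covering $A$. The eigenvalue of $\gamma$ on $\xi$ occurs at least twice, so it is $1$. Let $\gamma=s\nu$ be the Jordan decomposition. Then $s$ is a reflection with multiplier $\zeta$ whose root is orthogonal to $\xi$, and $\nu$ acts on $\C^{n-1}$ by a translation. Since $\nu^3=\gamma^3$ has a fixed point, this translation is trivial, and so $\nu=\nu_\xi(t)$ for some real $t$. Evaluating on the root of $s$ and on its orthogonal complement gives
\[
(\gamma-1)(\gamma-\zeta)=(1-\zeta)(\nu-1)\,.
\]
Now $1-\zeta$ is a unit times $\varpi$, so (\ref{poly}) gives $(\nu-1)L^*\subset mL$. By (\ref{content}), $t\in m\Z$, and hence $\nu\in\Gamma(m)$. So $\bar r$ is induced near the point by $s$. In Siegel coordinates defined by $\xi$ and a second isotropic vector orthogonal to the root, $s$ is a linear reflection of $\C^{n-1}$ and fixes the coordinate normal to $A$. This proves (b).

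\medskip
\noindent\emph{Proof of} (c). By adjunction $K_M|_A=-D|_A$, which is ample. It therefore suffices to treat $K_M-2R_r$, and we may assume that $R_r$ meets $A$.

If $\gamma,\gamma'\in U(m)$ then $\gamma\gamma'-\gamma'\gamma$ maps $L^*$ into $(m\varpi)^2L=3m^2L$. By (\ref{content}), commutators in the cusp group lie in $\nu_\xi(3m^2\Z)$, whereas its centre is $\nu_\xi(m\Z)$. Hence the class of $K_M|_A$ is divisible by $3m$ in $H^2(A,\Z)$.

Take a fixed point of $\bar r$ as the origin of $A$. Let $A_0$ be the identity component of the fixed locus, and let $A_1$ be the elliptic curve $(\bar r-1)A$. The Hermitian form representing $(K_M-2R_r)|_A$ is $\bar r$-invariant, so the tangent spaces of $A_0$ and $A_1$ are orthogonal for it. On $A_0$ it is positive, because $R_r\cap A$ is a union of translates of $A_0$. The divisor $R_r$ meets $A_1$ transversely in the three fixed points of an automorphism of order $3$. So
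\[
(K_M-2R_r)\cdot A_1\geq3m-6>0\,,
\]
and the form is positive definite. \qed

\end{document}
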